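\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Cont}{\mathrm{C}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
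\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\title[The Koch--Tataru Theorem for Measurable Viscosities]{On the Koch--Tataru Theorem for Fluids with Bounded Measurable Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Navier--Stokes equations on $\IR^d$, $d \in \{2,3,4\}$, remain globally well-posed for small data in $\BMO^{-1}$ if the Laplacian is replaced by $\dv(\mu \nabla \, \cdot)$ with arbitrary bounded, measurable and elliptic coefficients $\mu = \mu(x)$. As an application we obtain global existence and uniqueness for small $\BMO^{-1}$-data for a class of non-Newtonian fluids in two and three dimensions, which includes the Carreau model. Counterexamples show that the first result fails in every dimension $d \geq 5$, and that it fails in every dimension if $\mu$ may depend on time.
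\end{abstract}
\maketitle

\section{Introduction}

\noindent In 1964, Fujita and Kato~\cite{FK} constructed global solutions to the Navier--Stokes equations for initial velocities that are small in a scaling invariant norm. The class of admissible data was enlarged several times, notably to $\L^d(\IR^d)$ by Kato~\cite{Kato}, until Koch and Tataru~\cite{KT} reached in 2001 the space $\BMO^{-1}$ of divergences of $\BMO$-functions. Well-posedness is lost in the larger space $\dot{\mathrm{B}}^{-1}_{\infty,\infty}$, see~\cite{BP}, and uniqueness is lost for large data in $\BMO^{-1}$, see~\cite{CP}. \par
The argument in~\cite{KT} uses pointwise bounds for the Oseen kernel and the self-adjointness of the Laplacian. With rougher operators in mind, Auscher and Frey~\cite{AF} found a second proof based on tent spaces. They applied it to a scalar model equation with real measurable coefficients, in which there is no pressure and the semigroup has Gaussian kernel bounds. Tent space theories for linear parabolic equations with rough coefficients were developed in~\cite{AMP, AH}. \par
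In this article we treat the fluid equations themselves, that is,
\begin{align}
\label{Eq: NS}
 \partial_t u - \dv(\mu \nabla u) + \dv(u \otimes u) + \nabla \phi = 0, \quad \dv(u) = 0, \quad u(0) = u_0
\end{align}
in $(0,\infty) \times \IR^d$ with bounded measurable coefficients $\mu$. The linear part of~\eqref{Eq: NS} is the \textit{generalized Stokes operator} $A$. It is nonlocal, and no pointwise kernel bounds are available for its semigroup. Tolksdorf~\cite{T1, T2} began the study of off-diagonal estimates for $A$ and named~\cite{AF} among the results that rest on such estimates in the elliptic case. Haardt and Tolksdorf~\cite{HT} obtained polynomial decay of each order below $d+2$ and observed that this is enough to run the Carleson measure argument behind Kato's square root property. Recently, Haardt~\cite{Haardt} deduced $\L^q$-$\L^p$ estimates for the semigroup, which are the usual input for fixed point arguments in Lebesgue spaces. To our knowledge, it remained open whether the Koch--Tataru theorem holds for~\eqref{Eq: NS}. We will show that it does so for all $\mu$ if and only if $d \leq 4$.

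The coefficients are taken from the same class as in~\cite{HT}.

\begin{assumption}
\label{Ass: mu}
The function $\mu \colon \IR^d \to \mathcal{L}(\IC^{d \times d})$ is measurable and there are $\mu_\bullet, \mu^\bullet > 0$ such that $\|\mu\|_{\L^\infty} \leq \mu^\bullet$ and
\begin{align*}
 \Re \int_{\IR^d} \mu \nabla u \cdot \overline{\nabla u} \, \d x \geq \mu_\bullet \|\nabla u\|_{\L^2}^2 \qquad (u \in \H^1(\IR^d;\IC^d)).
\end{align*}
\end{assumption}

The solution space of~\cite{KT} requires $\sqrt{t}\, u$ to be bounded, which cannot be expected here. We work instead with the norms
\begin{align*}
 \|g\|_T &\coloneqq \sup_{x \in \IR^d,\, r > 0} \bigg( \int_0^{r^2} \fint_{B(x,r)} |g|^2 \, \d y \, \d t \bigg)^{\frac12}, \\
 \|u\|_{X_0} &\coloneqq \|u\|_T + \|\sqrt{t}\, \nabla u\|_T, \qquad \|u\|_X \coloneqq \|u\|_{X_0} + \|t \partial_t u\|_{X_0}
\end{align*}
and the corresponding Banach spaces. Solutions are understood in the weak sense of Definition~\ref{Def: Solution}. We write $u_\lin$ for the solution to~\eqref{Eq: NS} without the convective term. Our main result needs no continuity, no symmetry and no small oscillation of $\mu$.

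\begin{theorem}
\label{Thm: Main}
Let $d \in \{2,3,4\}$ and let $\mu$ satisfy Assumption~\ref{Ass: mu}. There are $\eps_0, \delta, C > 0$, depending only on $d$, $\mu_\bullet$ and $\mu^\bullet$, such that for each divergence-free $u_0$ with $\|u_0\|_{\BMO^{-1}} \leq \eps_0$ the system~\eqref{Eq: NS} has exactly one global solution with $\|u\|_X \leq \delta$. It satisfies
\begin{align}
\label{Eq: Main estimates}
 \|u\|_X + \sup_{t > 0} \|u(t)\|_{\BMO^{-1}} \leq C \|u_0\|_{\BMO^{-1}}, \qquad \|u - u_\lin\|_X \leq C \|u_0\|_{\BMO^{-1}}^2,
\end{align}
and the map $u_0 \mapsto u$ is Lipschitz continuous with values in $X$.
\end{theorem}

The methods also apply to viscosities that depend on the shear rate. Consider, for real-valued $u$, the system
\begin{align}
\label{Eq: GNS}
 \partial_t u - \dv S(x,\nabla u) + \dv(u \otimes u) + \nabla \phi = 0, \quad \dv(u) = 0, \quad u(0) = u_0.
\end{align}
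We assume that the fluid is approximately Newtonian at very low and at very high shear rates. The two limiting viscosities may be far apart.

\begin{assumption}
\label{Ass: S}
The function $S \colon \IR^d \times \IR^{d \times d} \to \IR^{d \times d}$ is measurable in its first variable, which we suppress. There are $K \geq 1$, $\theta \in (0,1)$ and real coefficients $\mu_0, \mu_\infty$ subject to Assumption~\ref{Ass: mu} such that for all $G, H \in \IR^{d \times d}$
\begin{enumerate}
 \item $|S(G) - S(H)| \leq K |G-H|$ and $(S(G) - S(H)) \cdot (G-H) \geq K^{-1} |\sym(G-H)|^2$,
 \item $N(G) \coloneqq S(G) - \mu_\infty G$ satisfies $|N(G) - N(H)| \leq K |G-H|^\theta$,
 \item $N_0(G) \coloneqq S(G) - \mu_0 G$ satisfies $|N_0(G)| \leq K |G|^{1+\theta}$.
\end{enumerate}
\end{assumption}

An example is the Carreau law
\begin{align*}
 S(x,G) = 2 \Big( \nu_\infty(x) + (\nu_0(x) - \nu_\infty(x)) (1 + |\sym G|^2)^{\frac{n-1}{2}} \Big) \sym G
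\end{align*}
with $0 \leq n < 1$ and bounded measurable functions $\nu_0 \geq \nu_\infty \geq c > 0$.

\begin{theorem}
\label{Thm: Non-Newtonian}
Let $d \in \{2,3\}$ and let $S$ satisfy Assumption~\ref{Ass: S}. There are $\eps_0, \delta, C > 0$, depending only on $d$ and the constants in this assumption, such that for each real, divergence-free $u_0$ with $\|u_0\|_{\BMO^{-1}} \leq \eps_0$ the system~\eqref{Eq: GNS} has exactly one global solution with $\|u\|_X \leq \delta$. It satisfies $\|u\|_X \leq C \|u_0\|_{\BMO^{-1}}$.
\end{theorem}

The well-posedness results for~\eqref{Eq: GNS} in three dimensions that we are aware of, such as~\cite{Bothe_Pruss, Chang_Jin}, concern data of positive smoothness. For data of size $\eps$ in $\BMO^{-1}$ the gradient is typically of size $\eps / t$, so that the flow passes through all shear rates. The last theorem shows that both restrictions in Theorem~\ref{Thm: Main} are necessary.

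\begin{theorem}
\label{Thm: Sharpness}
\begin{enumerate}
 \item Let $d \geq 5$. There are real symmetric coefficients $\mu$ subject to Assumption~\ref{Ass: mu} and a continuous, rapidly decaying, divergence-free $u_0$ such that $u_\lin(t) \notin \BMO^{-1}$ for every $t > 0$. The conclusion of Theorem~\ref{Thm: Main} is false for this $\mu$. If $d$ is even, then all multiples of $u_\lin$ solve the nonlinear equations as well.
 \item Let $d \geq 2$ and $\eps > 0$. There are a smooth real function $\nu = \nu(t,x)$ with $|\nu - 1| \leq \eps$ and a smooth, spatially periodic solution to~\eqref{Eq: NS} with $\mu = \nu \Id$ such that $\|u(0)\|_{\BMO^{-1}} \leq \eps$ and $\|u(1)\|_{\BMO^{-1}} \geq \eps^{-1}$.
\end{enumerate}
\end{theorem}

We take two things from~\cite{HT}. One is the square root property, which we use to show that $\BMO^{-1}$ is a suitable space of data for every $\mu$. The other is the idea that nonlocal decay of some order between $d$ and $d+2$ can replace locality in Carleson measure arguments. We fix the order $d+1$, so that the decay is expressed by energy estimates with the Poisson kernel as a weight. These are parabolic counterparts of the nonlocal Caccioppoli inequality in~\cite{T1}; for weighted energy estimates with constant viscosity see~\cite{FL}. The splitting of the Duhamel integral and the use of local averages in the Carleson condition are due to Auscher and Frey~\cite{AF}.

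The article is organized in the following way. Section~\ref{Sec: Weighted} contains the weighted estimates. In Section~\ref{Sec: Reduction} we reduce Theorem~\ref{Thm: Main} to a linear estimate, which is proved in Section~\ref{Sec: Carleson}. Theorem~\ref{Thm: Non-Newtonian} is the subject of Section~\ref{Sec: Non-Newtonian}, and the counterexamples are constructed in Section~\ref{Sec: Counterexamples}.

\subsection*{Notation}

We write $\alpha \lesssim \beta$ if $\alpha \leq C \beta$ with $C$ depending only on $d$ and the constants in the assumptions, and $\alpha \simeq \beta$ for two-sided estimates. Our conventions are $(\nabla u)_{\alpha i} = \partial_\alpha u_i$, $(u \otimes v)_{\alpha i} = u_\alpha v_i$ and $(\dv G)_i = \sum_\alpha \partial_\alpha G_{\alpha i}$. The subscript $\sigma$ indicates divergence-free fields and $\IP$ is the Leray projection. The norm of $u_0$ in $\BMO^{-1}$ is the infimum of $\|\Psi\|_{\BMO}$ over all $\Psi$ with $u_0 = \dv \Psi$. By $\ind_\tau$ we denote the characteristic function of the time interval $(0,\tau)$. \par
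Let $w_r(x) \coloneqq c_d \, r (r^2 + |x|^2)^{-(d+1)/2}$ be the Poisson kernel and put
\begin{align*}
 \|f\|_{x,r}^2 \coloneqq \int_{\IR^d} w_r(x-y) |f(y)|^2 \, \d y \qquad (x \in \IR^d, \ r > 0).
\end{align*}
All these norms define the same space $\L^2_w$, in which $\L^2$ is dense. We set $\H^1_w \coloneqq \{ f \in \L^2_w : \nabla f \in \L^2_w \}$ and equip $\H^{-1}_w \coloneqq \{ f_0 + \dv f_1 : f_0, f_1 \in \L^2_w \}$ with the quotient norm. Recall that $w_r * w_\rho = w_{r + \rho}$, that $|\nabla w_r| \lesssim r^{-1} w_r$ and that $w_r \simeq w_\rho$ if $r \simeq \rho$. Consequently,
\begin{align}
\label{Eq: Averages}
 \|f\|_{x,r}^2 \simeq \int_{\IR^d} w_r(x-y) \fint_{B(y,\rho)} |f|^2 \, \d z \, \d y \simeq \int_{\IR^d} w_r(x-y) \|f\|_{y,\rho}^2 \, \d y \qquad (\rho \leq r).
\end{align}
In particular, bounds that are uniform in the center pass from smaller to larger radii, and $\|g\|_T^2 \simeq \sup_{x,r} \int_0^{r^2} \|g(t)\|_{x,r}^2 \, \d t$. The John--Nirenberg inequality gives
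\begin{align}
\label{Eq: BMO}
 \Big\| \Psi - \fint_{B(x,r)} \Psi \, \d y \Big\|_{x,r} \lesssim \|\Psi\|_{\BMO}.
\end{align}

\section{Weighted $\L^2$-theory of the generalized Stokes system}
\label{Sec: Weighted}

\noindent In this section $d \geq 2$ is arbitrary. The letter $S$ stands either for $S(G) = \mu G$ with $\mu$ as in Assumption~\ref{Ass: mu} or for a stress as in Assumption~\ref{Ass: S}; in the second case all functions are real. We begin with the pressure. Fix $\chi \in \Cont_c^\infty(\IR^d)$ with $\chi = 1$ near the origin, let $m(\xi) G \coloneqq |\xi|^{-2} \sum_{\alpha,i} \xi_\alpha \xi_i G_{\alpha i}$, and let $\pi_r$ and $K_r$ be the Fourier multipliers with symbols $(1 - \chi(r\xi)) m(\xi)$ and $\mathrm{i} \xi \chi(r\xi) m(\xi)$. For all $r > 0$ and $G \in \L^2$ we then have
\begin{align}
\label{Eq: Pressure splitting}
 \IP \dv G = \dv G - \nabla \pi_r G - K_r G.
\end{align}

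\begin{lemma}
\label{Lem: Pressure}
We have $\|\pi_r G\|_{x,r} + r \|K_r G\|_{x,r} \lesssim \|G\|_{x,r}$ for all $x$ and $r$. Hence, $\IP \dv$ extends to a bounded operator from $\L^2_w$ to $\H^{-1}_w$ that satisfies~\eqref{Eq: Pressure splitting}. If $\Psi \in \BMO$ and $\dv \dv \Psi = 0$, then $\IP \dv \Psi = \dv \Psi$.
\end{lemma}

\begin{proof}
The part of the symbol of $K_1$ at $|\xi| \simeq 2^{-k}$ has a kernel bounded by $C 2^{-k(d+1)} (1 + 2^{-k}|x|)^{-d-2}$. By summation and scaling, the kernel of $r K_r$ is bounded by $C w_r$, so that $r |K_r G(y)| \lesssim \|G\|_{y,r}$. The operator $\pi_r$ is bounded on $\L^2$ and, its symbol being smooth, its kernel is bounded by $C w_r$ outside of $B(0,r)$. Splitting $G$ into its parts inside and outside of $B(y,2r)$ gives $\fint_{B(y,r)} |\pi_r G|^2 \, \d z \lesssim \|G\|_{y,r}^2$. Now, the estimate follows from~\eqref{Eq: Averages}. \par
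If $\dv \dv \Psi = 0$, then $\pi_r \Psi = 0$, because $\pi_r$ is the composition of $\dv \dv$ with a smooth multiplier. Thus, $K_r \Psi$ is independent of $r$ by~\eqref{Eq: Pressure splitting}. Since $K_r$ annihilates constants,~\eqref{Eq: BMO} yields $|K_r \Psi| \lesssim r^{-1} \|\Psi\|_{\BMO}$ and we let $r \to \infty$.
\end{proof}

By density, $\IP \dv G$ is divergence-free and differs from $\dv G$ by a gradient for every $G \in \L^2_w$. This gradient accounts for the pressure in the next definition.

\begin{definition}
\label{Def: Solution}
Let $F \in \L^2_\loc((0,\infty);\L^2_w)$. A \emph{solution with forcing $F$} is a divergence-free $u \in \L^2_\loc((0,\infty);\H^1_w)$ that satisfies
\begin{align}
\label{Eq: Stokes}
 \partial_t u = \IP \dv(S(\nabla u) + F)
\end{align}
in the sense of distributions. It has the \emph{initial value} $u_0$ if $u(t) \to u_0$ in $\H^{-1}_w$ as $t \to 0$. Solutions to~\eqref{Eq: NS} and~\eqref{Eq: GNS} are those with $F = - u \otimes u$.
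\end{definition}

We call $\Sigma$ a \emph{dissipative flux} for $z$ if $|\Sigma| \leq C |\nabla z|$ and if, for almost all times and all $x$ and $r$,
\begin{align*}
 \Re \int_{\IR^d} w_r(x-y) \, \Sigma \cdot \overline{\nabla z} \, \d y \geq C^{-1} \|\nabla z\|_{x,r}^2 - C r^{-2} \|z\|_{x,r}^2.
\end{align*}
The function $S(\nabla u) - S(\nabla v)$ is a dissipative flux for $z = u - v$. To see this, apply G\r{a}rding's inequality, or Korn's inequality $\|\nabla \varphi\|_{\L^2}^2 \leq 2 \|\sym \nabla \varphi\|_{\L^2}^2$, to $\varphi = w_r(x - \cdot)^{1/2} z$. The property is preserved, with the same $C$, if $z$ and $\Sigma$ are multiplied by a real function of $t$.

\begin{proposition}[Nonlocal energy estimate]
\label{Prop: Energy}
Let $z \in \L^2(a,b;\H^1_w)$ be divergence-free with dissipative flux $\Sigma$ and suppose that
\begin{align*}
 \partial_t z = \IP \dv(\Sigma + F) + f_0 + \dv f_1 \quad \text{with} \quad F, f_0, f_1 \in \L^2(a,b;\L^2_w).
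\end{align*}
Then $z \in \Cont([a,b];\L^2_w)$ and, whenever $b - a \leq r^2$,
\begin{align*}
 \sup_{[a,b]} \|z\|_{x,r}^2 + \int_a^b \|\nabla z\|_{x,r}^2 \, \d t \lesssim \|z(a)\|_{x,r}^2 + \int_a^b \big( \|F\|_{x,r}^2 + (b-a) \|f_0\|_{x,r}^2 + \|f_1\|_{x,r}^2 \big) \, \d t.
\end{align*}
\end{proposition}

\begin{proof}
Write $w = w_r(x - \cdot)$ and $\|\cdot\| = \|\cdot\|_{x,r}$. Since $w^{1/2} z \in \L^2(a,b;\H^1) \cap \H^1(a,b;\H^{-1})$, the function $z$ is continuous and $\frac{\d}{\d t} \|z\|^2 = 2 \Re \langle \partial_t z, w z \rangle$. Insert~\eqref{Eq: Pressure splitting} with $G = \Sigma + F$. As $\dv(wz) = \nabla w \cdot z$, Lemma~\ref{Lem: Pressure} shows that both pressure terms are bounded by $C r^{-1} \|G\| \|z\|$. Thus, Young's inequality and $r^{-2} \leq (b-a)^{-1}$ give
\begin{align*}
 \frac{\d}{\d t} \|z\|^2 + C^{-1} \|\nabla z\|^2 \leq C \Big( \frac{\|z\|^2}{b-a} + \|F\|^2 + (b-a) \|f_0\|^2 + \|f_1\|^2 \Big),
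\end{align*}
and Gronwall's lemma applies.
\end{proof}

Here and below, a condition like $b - a \leq r^2$ can be relaxed to $b - a \lesssim r^2$, because comparable radii give comparable weights.

\begin{corollary}
\label{Cor: Uniqueness}
Let $S(G) = \mu G$. Two solutions with the same initial value, whose forcings agree on $(0,\tau)$, agree on $(0,\tau)$.
\end{corollary}

\begin{proof}
Let $u$ be their difference and $0 < s < \tau$. Then $z(t) \coloneqq \int_s^t u \, \d t'$ satisfies $\partial_t z = \IP \dv(\mu \nabla z) + u(s)$ on $(s,\tau)$ and $z(s) = 0$. By Proposition~\ref{Prop: Energy}, the $\L^2_w$-norm of $\int_{t_1}^{t_2} u \, \d t = z(t_2) - z(t_1)$ is at most $C_\tau \|u(s)\|_{\H^{-1}_w}$ for $s < t_1 < t_2 < \tau$. Let $s \to 0$.
\end{proof}

Since $S$ does not depend on time, the energy estimate can also be applied to time derivatives.

\begin{lemma}
\label{Lem: Interior}
Let $u$ be a solution with forcing $F$, let $0 < t \leq r^2$ and write $\|\cdot\| = \|\cdot\|_{x,r}$. Then
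\begin{align}
\label{Eq: Caccioppoli}
 \int_{t/2}^t s \|\nabla u\|^2 \, \d s \lesssim \int_{t/4}^t \big( \|u\|^2 + s \|F\|^2 \big) \, \d s.
\end{align}
If in addition $\partial_t F \in \L^2_\loc((0,\infty);\L^2_w)$, then
\begin{align}
\label{Eq: Time derivative}
\begin{split}
 &t^2 \|\nabla u(t)\|^2 + t^3 \|\partial_t u(t)\|^2 + \int_{t/2}^t \big( s^2 \|\partial_s u\|^2 + s^3 \|\nabla \partial_s u\|^2 \big) \, \d s \\
 &\qquad \lesssim \int_{t/8}^t \big( \|u\|^2 + s \|F\|^2 + s^3 \|\partial_s F\|^2 \big) \, \d s.
\end{split}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth with $\zeta = 0$ on $(0,t/3)$, $\zeta = 1$ on $(t/2,\infty)$ and $|\zeta'| \lesssim 1/t$. Proposition~\ref{Prop: Energy} for $z = \zeta u$ and $f_0 = \zeta' u$ gives~\eqref{Eq: Caccioppoli}. Next, let $D_h u(s) \coloneqq h^{-1} (u(s) - u(s-h))$ with $0 < h < t/12$. Equation~\eqref{Eq: Stokes} expresses $D_h u$ as $\IP \dv$ of a time average, whence
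\begin{align*}
 \partial_s (\zeta D_h u) = \IP \dv \Big( \zeta D_h S(\nabla u) + \zeta D_h F + \zeta' \fint_{s-h}^s (S(\nabla u) + F) \, \d s' \Big).
\end{align*}
The first term in the bracket is a dissipative flux for $\zeta D_h u$. Proposition~\ref{Prop: Energy} and the limit $h \to 0$ yield
\begin{align*}
 \operatorname*{ess\,sup}_{(t/2,t)} \|\partial_s u\|^2 + \int_{t/2}^t \|\nabla \partial_s u\|^2 \, \d s \lesssim \int_{t/4}^t \big( \|\partial_s F\|^2 + t^{-2} \|\nabla u\|^2 + t^{-2} \|F\|^2 \big) \, \d s.
\end{align*}
In particular, $\nabla u$ is continuous in time. By~\eqref{Eq: Stokes}, $\partial_s u$ is then continuous with values in $\H^{-1}_w$, and the bound on $\|\partial_s u\|$ holds at $s = t$. We conclude by~\eqref{Eq: Caccioppoli} and by the elementary inequality
\begin{align}
\label{Eq: Sobolev in time}
 t \|g(t)\|^2 \lesssim \int_{t/2}^t \big( \|g\|^2 + s^2 \|\partial_s g\|^2 \big) \, \d s
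\end{align}
for $g = \nabla u$.
\end{proof}

Summing over dyadic time intervals, we find for every solution with forcing $F$ that
\begin{align}
\label{Eq: X by T}
 \|u\|_{X_0} \lesssim \|u\|_T + \|\sqrt{t}\, F\|_T \quad \text{and} \quad \|u\|_X \lesssim \|u\|_T + \|\sqrt{t}\, F\|_T + \|t^{3/2} \partial_t F\|_T.
\end{align}

We turn to the semigroup. The operator $\cA \coloneqq - \IP \dv(\mu \nabla \, \cdot)$ with domain $\H^1_\sigma$ is sectorial of angle less than $\pi/2$ in $\H^{-1}_\sigma$, and the generalized Stokes operator $A$ is its part in $\L^2_\sigma$, see~\cite[Sec.~2]{HT}. For $\Psi \in \L^2(\IR^d;\IC^{d \times d})$ and $t > 0$ define
\begin{align*}
 E_t \Psi \coloneqq \e^{-t\cA} \IP \dv \Psi, \qquad V_t \Psi \coloneqq \int_0^t E_s \Psi \, \d s, \qquad U_t \Psi \coloneqq \Psi + \mu \nabla V_t \Psi.
\end{align*}
By semigroup theory, $V_t \Psi \to 0$ in $\H^1_\sigma$ as $t \to 0$ and
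\begin{align}
\label{Eq: Identities}
 E_t = \IP \dv U_t, \qquad E_{t+s} = E_t U_s.
\end{align}

\begin{proposition}
\label{Prop: Semigroup}
For $0 < t \leq r^2$ we have
\begin{align}
\label{Eq: Semigroup bounds}
 \|\nabla V_t \Psi\|_{x,r} + t^{\frac12} \|E_t \Psi\|_{x,r} + t \|\nabla E_t \Psi\|_{x,r} + t^{\frac32} \|\partial_t E_t \Psi\|_{x,r} \lesssim \|\Psi\|_{x,r}.
\end{align}
The operators $E_t$, $V_t$ and $U_t$ extend to $\L^2_w$, and $E_t$ and $V_t$ annihilate constants. For $\Psi \in \L^2_w$, the function $t \mapsto E_t \Psi$ is the solution with forcing $0$ and initial value $\IP \dv \Psi$. If $\Psi$ vanishes on $B(x,2r)$, then
\begin{align}
\label{Eq: Off-diagonal}
 \fint_{B(x,r)} \big( |U_t \Psi|^2 + t |E_t \Psi|^2 \big) \, \d y \lesssim \frac{\sqrt{t}}{r} \|\Psi\|_{x,r}^2 \qquad (0 < t \leq r^2).
\end{align}
\end{proposition}

\begin{proof}
The function $t \mapsto V_t \Psi$ is a solution with forcing $\Psi$ and initial value $0$. Hence, $\|V_t \Psi\|_{x,r}^2 \lesssim t \|\Psi\|_{x,r}^2$ by Proposition~\ref{Prop: Energy}. Applying~\eqref{Eq: Time derivative} to this solution bounds the first two terms in~\eqref{Eq: Semigroup bounds}. Applying it afterwards to $t \mapsto E_t \Psi$ bounds the other two. By density, the operators, the equations they solve, the identities~\eqref{Eq: Identities} and the convergence $U_t \Psi \to \Psi$ as $t \to 0$ extend to $\L^2_w$. This identifies the initial value of $E_t \Psi$. If $\Psi$ is constant, then $\IP \dv \Psi = 0$, so that $V_t \Psi$ and $E_t \Psi$ vanish by Corollary~\ref{Cor: Uniqueness}. \par
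Finally, let $B = B(x,r)$. We have $\int_B |g|^2 \, \d y \lesssim \int_B \|g\|_{y,\sqrt{t}}^2 \, \d y$ for every $g$. If $y \in B$ and $z \notin 2B$, then $w_{\sqrt{t}}(y-z) \lesssim r^{-1} \sqrt{t} \, w_r(x-z)$. Thus,~\eqref{Eq: Off-diagonal} follows from~\eqref{Eq: Semigroup bounds} with center $y$ and radius $\sqrt{t}$.
\end{proof}

\section{Reduction to a linear estimate}
\label{Sec: Reduction}

\noindent For a function $F$ on $(0,\infty) \times \IR^d$ we introduce the local averages and the Carleson norm
\begin{align*}
 [F](t,y) \coloneqq \bigg( \fint_{B(y,\sqrt{t})} |F(t,z)|^2 \, \d z \bigg)^{\frac12}, \qquad \|F\|_{\mathcal{C}} \coloneqq \sup_{x,r} \int_0^{r^2} \fint_{B(x,r)} [F] \, \d y \, \d t.
\end{align*}
Fubini's theorem shows that $\|[F]\|_T \simeq \|F\|_T$. Forcings will be measured by
\begin{align*}
 \|F\|_{Y_0} \coloneqq \|F\|_{\mathcal{C}} + \|\sqrt{t}\, F\|_T, \qquad \|F\|_Y \coloneqq \|F\|_{Y_0} + \|t^{3/2} \partial_t F\|_T.
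\end{align*}

\begin{proposition}[Linear estimate]
\label{Prop: Linear}
Let $d \geq 2$ and $S(G) = \mu G$. For each divergence-free $u_0 \in \BMO^{-1}$ and each $F \in Y_0$ there is a unique solution $u$ with forcing $F$ and initial value $u_0$. It has the form $u(t) = u_0 + \IP \dv \Theta(t)$ with $\Theta \in \Cont([0,\infty);\L^2_w)$ and
\begin{align}
\label{Eq: Linear}
 \|u\|_{X_0} + \sup_{x,t} \|\Theta(t)\|_{x,\sqrt{t}} \lesssim \|u_0\|_{\BMO^{-1}} + \|F\|_{Y_0}.
\end{align}
If $F \in Y$, then $\|u\|_X \lesssim \|u_0\|_{\BMO^{-1}} + \|F\|_Y$, and for $d \leq 4$ the same bound holds for $\sup_{t>0} \|u(t)\|_{\BMO^{-1}}$.
\end{proposition}

\begin{remark}
\label{Rem: Causality}
By Corollary~\ref{Cor: Uniqueness}, estimate~\eqref{Eq: Linear} can be localized in time: it holds on $(0,\tau)$, with $\|\ind_\tau F\|_{Y_0}$ on the right-hand side, for every solution with initial value $u_0$ and $\ind_\tau F \in Y_0$.
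\end{remark}

The restriction on the dimension comes from the embedding $\H^1 \subseteq \L^4$.

\begin{lemma}
\label{Lem: Product}
Let $d \leq 4$. Then $\|u \otimes v\|_{Y_0} \lesssim \|u\|_X \|v\|_{X_0}$ and $\|u \otimes v\|_Y \lesssim \|u\|_X \|v\|_X$. Moreover,
\begin{align}
\label{Eq: Product}
 \|(u \otimes v)(t)\|_{x,r} \lesssim \|u\|_X \big( t^{-\frac12} \|v(t)\|_{x,r} + \|\nabla v(t)\|_{x,r} \big) \qquad (0 < t \leq r^2).
\end{align}
The same estimates hold for $v \otimes u$.
\end{lemma}

\begin{proof}
Put $b_u \coloneqq [u] + \sqrt{t}\, [\nabla u]$, so that $\|b_u\|_T \lesssim \|u\|_{X_0}$. Sobolev's inequality and~\eqref{Eq: Sobolev in time} give
\begin{align}
\label{Eq: Lp bound}
 \bigg( \fint_{B(y,\sqrt{t})} |u(t)|^p \, \d z \bigg)^{\frac1p} \lesssim b_u(t,y) \lesssim t^{-\frac12} \|u\|_X
\end{align}
for $p = 4$, and also for $p = 6$ if $d \leq 3$. Thus, $[u \otimes v] \lesssim b_u b_v$, and $\|u \otimes v\|_{\mathcal{C}} \lesssim \|u\|_{X_0} \|v\|_{X_0}$ by the Cauchy--Schwarz inequality. Furthermore, $\sqrt{t}\, [u \otimes v] \lesssim \|u\|_X b_v$. This implies $\|\sqrt{t}\, u \otimes v\|_T \lesssim \|u\|_X \|v\|_{X_0}$ and, by~\eqref{Eq: Averages}, also~\eqref{Eq: Product}. For the $Y$-norm, apply the bound in $T$ to the two terms of $t \partial_t (u \otimes v) = t \partial_t u \otimes v + u \otimes t \partial_t v$.
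\end{proof}

We postpone the proof of Proposition~\ref{Prop: Linear} and first deduce the main result.

\begin{proof}[Proof of Theorem~\ref{Thm: Main}]
For $u, v \in X$ let $Q(u,v)$ be the solution with forcing $- u \otimes v$ and initial value $0$. Proposition~\ref{Prop: Linear} and Lemma~\ref{Lem: Product} provide $C_1 \geq 1$ with
\begin{align*}
 \|u_\lin\|_X \leq C_1 \|u_0\|_{\BMO^{-1}} \quad \text{and} \quad \|Q(u,v)\|_X \leq C_1 \|u\|_X \|v\|_X.
\end{align*}
By uniqueness for the linear problem, $u \in X$ solves~\eqref{Eq: NS} if and only if $u = u_\lin + Q(u,u)$. For $\delta \coloneqq (4C_1)^{-1}$ and $\eps_0 \coloneqq \delta / (2C_1)$, the right-hand side maps the closed ball of radius $\delta$ in $X$ into itself and has Lipschitz constant at most $1/2$ there. This yields existence, uniqueness, the Lipschitz dependence on $u_0$, and the bounds $\|u\|_X \leq 2 \|u_\lin\|_X$ and $\|u - u_\lin\|_X \leq C_1 \|u\|_X^2$. The bound in $\BMO^{-1}$ is the last statement of Proposition~\ref{Prop: Linear}.
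\end{proof}

\begin{remark}
\label{Rem: Forcing}
The same proof allows for an additional forcing $F \in Y$ in~\eqref{Eq: NS}. If $\|u_0\|_{\BMO^{-1}} + \|F\|_Y$ is small enough, there is a solution with $\|u\|_X \lesssim \|u_0\|_{\BMO^{-1}} + \|F\|_Y$. It is real if $\mu$, $u_0$ and $F$ are real.
\end{remark}

\section{The Carleson measure argument}
\label{Sec: Carleson}

\noindent The bound $\|E_t \Psi\|_{x,r}^2 \lesssim t^{-1} \|\Psi\|_{x,r}^2$ just fails to be integrable at $t = 0$. The missing information is supplied by~\cite[Thm.~1.2]{HT}, which states that the domain of $A^{1/2}$ is $\H^1_\sigma$ and that
\begin{align}
\label{Eq: Kato}
 \|A^{1/2} v\|_{\L^2} \simeq \|\nabla v\|_{\L^2} \qquad (v \in \H^1_\sigma)
\end{align}
with constants depending only on $d$, $\mu_\bullet$ and $\mu^\bullet$. It also applies to $A^*$, which is the generalized Stokes operator with coefficients $\mu^*$.

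\begin{lemma}[Localized square function estimate]
\label{Lem: Square function}
For all $\Psi \in \L^2_w$, $x \in \IR^d$ and $r > 0$ we have
\begin{align*}
 \int_0^{r^2} \|E_t \Psi\|_{x,r}^2 \, \d t \lesssim \|\Psi\|_{x,r}^2.
\end{align*}
\end{lemma}

\begin{proof}
First, let $\Psi \in \L^2$. By~\eqref{Eq: Kato} for $A^*$ and the Riesz representation theorem, there is $g \in \L^2_\sigma$ with $\|g\|_{\L^2} \lesssim \|\Psi\|_{\L^2}$ and $- \langle \Psi, \nabla v \rangle = \langle g, (A^*)^{1/2} v \rangle$ for all $v \in \H^1_\sigma$. The choice $v = \e^{-tA^*} f$ with $f \in \L^2_\sigma$ reveals that $E_t \Psi = A^{1/2} \e^{-tA} g$. As $A$ is m-accretive and sectorial of angle less than $\pi/2$, McIntosh's quadratic estimates~\cite[Thms.~7.1.7 and~7.3.1]{Haase} yield
\begin{align*}
 \int_0^\infty \|E_t \Psi\|_{\L^2}^2 \, \d t = \int_0^\infty \|(tA)^{1/2} \e^{-tA} g\|_{\L^2}^2 \, \frac{\d t}{t} \lesssim \|\Psi\|_{\L^2}^2.
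\end{align*}
Now, let $\Psi \in \L^2_w$ and $B = B(y,r)$. We use this estimate for $\ind_{2B} \Psi$ and~\eqref{Eq: Off-diagonal} for the rest of $\Psi$ to get
\begin{align*}
 \int_0^{r^2} \fint_B |E_t \Psi|^2 \, \d z \, \d t \lesssim \fint_{2B} |\Psi|^2 \, \d z + \|\Psi\|_{y,r}^2 \int_0^{r^2} \frac{\d t}{r \sqrt{t}} \lesssim \|\Psi\|_{y,r}^2.
\end{align*}
It remains to integrate against $w_r(x-y) \, \d y$ and to use~\eqref{Eq: Averages}.
\end{proof}

The main part of the Duhamel integral will be of the form $E_t \Psi$. The next lemma controls the corresponding $\Psi$.

\begin{lemma}
\label{Lem: Carleson}
Let $F \in Y_0$ vanish for small times. Then for all $x$ and $r$
\begin{align*}
 \bigg\| \int_0^{r^2} U_s F(s) \, \d s \bigg\|_{x,r} + \bigg\| \int_0^{r^2} |F(s)| \, \d s \bigg\|_{x,r} \lesssim \|F\|_{Y_0}.
\end{align*}
The bound for the second term holds for all $F \in Y_0$.
\end{lemma}

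\begin{proof}
By~\eqref{Eq: Averages} it suffices to bound the $\L^2$-averages over an arbitrary ball $B = B(x,r)$. Split $F = F_1 + F_2$ with $F_1 \coloneqq \ind_{2B} F$. By~\eqref{Eq: Off-diagonal} and the Cauchy--Schwarz inequality, the contribution of $F_2$ to the first term is at most
\begin{align*}
 C r^{-\frac12} \int_0^{r^2} s^{\frac14} \|F(s)\|_{x,r} \, \d s \lesssim \|\sqrt{s}\, F\|_T.
\end{align*}
We treat $F_1$ by duality. The $\L^2$-adjoint of $\nabla V_s$ is the same operator with $\mu^*$ in place of $\mu$. Since $U_s^* = \Id + (\nabla V_s)^* \mu^*$, estimate~\eqref{Eq: Semigroup bounds} gives $\|U_s^* h\|_{y,\sqrt{s}} \lesssim \|h\|_{y,\sqrt{s}}$ for $h \in \L^2$. Averaging over balls of radius $\sqrt{s}$, we find
\begin{align*}
 \bigg| \int_0^{r^2} \langle F_1(s), U_s^* h \rangle \, \d s \bigg| \lesssim \int_0^{r^2} \int_{3B} \|h\|_{y,\sqrt{s}} \, [F](s,y) \, \d y \, \d s.
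\end{align*}
Carleson's lemma~\cite[Sec.~II.2]{Stein} states, in parabolic scaling, that
\begin{align*}
 \int_0^\infty \int_{\IR^d} g \, [F] \, \d y \, \d s \lesssim \|F\|_{\mathcal{C}} \int_{\IR^d} \sup_{|y-z| < \sqrt{s}} g(s,y) \, \d z \qquad (g \geq 0).
\end{align*}
For $g(s,y) = \ind_{(0,r^2) \times 3B}(s,y) \|h\|_{y,\sqrt{s}}$, the supremum vanishes outside of $4B$ and is bounded by $C M(|h|^2)(z)^{1/2}$, where $M$ is the Hardy--Littlewood maximal operator. The weak type $(1,1)$ of $M$ implies $\int_{4B} M(|h|^2)^{1/2} \, \d z \lesssim |B|^{1/2} \|h\|_{\L^2}$. Hence, the $\L^2$-norm of $\int_0^{r^2} U_s F_1(s) \, \d s$ is at most $C |B|^{1/2} \|F\|_{\mathcal{C}}$. \par
For the second term only $F_1$ matters, and the same duality argument applies to $|F_1|$ with $U_s$ replaced by the identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: Linear}]
Uniqueness was shown in Corollary~\ref{Cor: Uniqueness}. In order to prove existence and~\eqref{Eq: Linear}, we treat $u_0$ and $F$ separately. \par
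Let $F = 0$ and $u_0 = \dv \Psi$ with $\Psi \in \BMO$. By Lemma~\ref{Lem: Pressure} and Proposition~\ref{Prop: Semigroup}, the solution is $u(t) = E_t \Psi$ and we can take $\Theta(t) = \mu \nabla V_t \Psi$. Neither changes if a constant is subtracted from $\Psi$. Thus,~\eqref{Eq: Linear} follows from Lemma~\ref{Lem: Square function} together with~\eqref{Eq: BMO},~\eqref{Eq: X by T} and~\eqref{Eq: Semigroup bounds}. \par
Next, let $u_0 = 0$ and suppose that $F$ vanishes for small times. Then $F \in \L^2(0,\tau;\L^2_w)$ for all $\tau$, and the solution is
\begin{align*}
 u(t) = \int_0^t E_{t-s} F(s) \, \d s = \IP \dv \Theta(t), \qquad \Theta(t) \coloneqq \int_0^t U_{t-s} F(s) \, \d s.
\end{align*}
Indeed, this is classical for $F \in \L^2(0,\tau;\L^2)$ and extends by density due to Propositions~\ref{Prop: Energy} and~\ref{Prop: Semigroup}. Fix $x$ and $r$. By~\eqref{Eq: Identities} we have for almost every $t < r^2$
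\begin{align*}
 u(t) = E_t \int_0^{r^2} U_s F(s) \, \d s + \int_0^{r^2} \big( \ind_{\{s < t\}} E_{t-s} - E_{t+s} \big) F(s) \, \d s.
\end{align*}
By Lemmas~\ref{Lem: Square function} and~\ref{Lem: Carleson}, the first term has norm at most $C \|F\|_{Y_0}$ in $\L^2(0,r^2;\|\cdot\|_{x,r})$. By~\eqref{Eq: Semigroup bounds}, the operator in the second term has norm at most $C k(t,s)$ with respect to $\|\cdot\|_{x,r}$, where
\begin{align*}
 k(t,s) \coloneqq s t^{-\frac32} \ind_{\{s < t/2\}} + (t-s)^{-\frac12} \ind_{\{t/2 \leq s < t\}} + s^{-\frac12} \ind_{\{s \geq t\}}.
\end{align*}
The kernel $k(t,s) s^{-1/2}$ is homogeneous of degree $-1$ and $\int_0^\infty k(1,s) s^{-1} \, \d s$ is finite. By Schur's test it defines a bounded operator on $\L^2(0,\infty)$, which we apply to $\ind_{r^2}(s) \sqrt{s}\, \|F(s)\|_{x,r}$. Altogether $\|u\|_T \lesssim \|F\|_{Y_0}$, and~\eqref{Eq: X by T} gives the bound in $X_0$. \par
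To estimate $\Theta$, we write $U_{t-s} = U_t + (U_{t-s} - U_t)$. Since $\partial_t U_t = \mu \nabla E_t$, the difference has norm at most $C s / t$ by~\eqref{Eq: Semigroup bounds}. Therefore,
\begin{align}
\label{Eq: Theta}
 \|\Theta(t)\|_{x,r} \lesssim \bigg\| \int_0^t |F(s)| \, \d s \bigg\|_{x,r} + \bigg( \int_0^t s \|F(s)\|_{x,r}^2 \, \d s \bigg)^{\frac12} \qquad (t \leq r^2),
\end{align}
which is at most $C \|F\|_{Y_0}$ by Lemma~\ref{Lem: Carleson}. \par
For general $F \in Y_0$ let $u_n$ and $\Theta_n$ belong to $F_n \coloneqq (1 - \ind_{1/n}) F$. By~\eqref{Eq: Theta} for $F_n - F_m$ and dominated convergence, $(\Theta_n)$ converges in $\Cont([0,\tau];\L^2_w)$ for each $\tau$ to some $\Theta$ with $\Theta(0) = 0$. As $(u_n)$ is bounded in $X_0$, the function $u \coloneqq \IP \dv \Theta$ is a solution with forcing $F$ and initial value $0$ that satisfies~\eqref{Eq: Linear}. \par
Finally, let $u_0$ be arbitrary, $F \in Y$ and $\kappa \coloneqq \|u_0\|_{\BMO^{-1}} + \|F\|_Y$. Then $\|u\|_X \lesssim \kappa$ by~\eqref{Eq: X by T}. Let $d \leq 4$ and $f \coloneqq u(t)$. By~\cite[Thm.~1]{KT}, the norm of $f$ in $\BMO^{-1}$ is comparable to the norm of $s \mapsto \e^{s\Delta} f$ in $T$, so that we have to show
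\begin{align*}
 \int_0^{r^2} \|\e^{s\Delta} f\|_{x,r}^2 \, \d s \lesssim \kappa^2.
\end{align*}
For $r \geq \sqrt{t}$ this follows from $f = u_0 + \IP \dv \Theta(t)$,~\eqref{Eq: Linear} and Lemma~\ref{Lem: Square function} with $\mu = \Id$. For $r < \sqrt{t}$, H\"older's inequality and~\eqref{Eq: Lp bound} bound the $\L^2$-average of $f$ over any ball of radius $r$ by $C (\sqrt{t}/r)^{d/4} t^{-1/2} \kappa \leq C \kappa / r$. Hence, $\|\e^{s\Delta} f\|_{x,r} \lesssim \|f\|_{x,r} \lesssim \kappa / r$ for $s \leq r^2$.
\end{proof}

\section{Non-Newtonian fluids}
\label{Sec: Non-Newtonian}

\noindent In this section $d \in \{2,3\}$, all functions are real, and $S$ satisfies Assumption~\ref{Ass: S}. If the data have size $\eps$, we will compare the flow with the Newtonian one for $\mu_\infty$ before time $\eps$ and with the one for $\mu_0$ afterwards. The second comparison needs higher integrability of the gradient, which we obtain as in Giaquinta and Modica~\cite{GM}.

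\begin{lemma}
\label{Lem: Meyers}
There is $q \in (2,3]$ with the following property. Let $B$ be a ball of radius $r$ and let $f \in \L^2(2B)$ and $F \in \L^3(2B)$. If $u \in \H^1(2B)$ is divergence-free and $\dv(S(\nabla u) + F) - f$ annihilates all divergence-free test functions on $2B$, then
\begin{align*}
 \bigg( \fint_B |\nabla u|^q \, \d x \bigg)^{\frac1q} \lesssim \bigg( \fint_{2B} \big( |\nabla u|^2 + r^2 |f|^2 \big) \, \d x \bigg)^{\frac12} + \bigg( \fint_{2B} |F|^3 \, \d x \bigg)^{\frac13}.
\end{align*}
\end{lemma}

\begin{proof}
Solve $\Delta g = f$ in $\H^1_0(2B)$. By $\H^2$-regularity and Sobolev's inequality, $\nabla g$ can be absorbed into $F$, so that we may assume $f = 0$. Let $B'$ be a ball of radius $\rho$ with $2B' \subseteq 2B$, let $\eta$ be a standard cut-off function between $B'$ and $2B'$, and let $c$ be the mean of $u$ over $2B'$. Bogovski\u{\i}'s operator~\cite[Sec.~III.3]{Galdi} provides $\psi \in \H^1_0(2B')$ with $\dv \psi = \nabla (\eta^2) \cdot (u-c)$ and $\|\nabla \psi\|_{\L^2} \lesssim \rho^{-1} \|u-c\|_{\L^2(2B')}$. Test the equation with $\eta^2 (u-c) - \psi$. Assumption~\ref{Ass: S}~(1), Korn's inequality for $\eta(u-c)$ and the Sobolev--Poincar\'e inequality give for every $\gamma > 0$
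\begin{align*}
 \fint_{B'} |\nabla u|^2 \, \d x \leq \gamma \fint_{2B'} |\nabla u|^2 \, \d x + C_\gamma \bigg( \fint_{2B'} |\nabla u|^{\frac{2d}{d+2}} \, \d x \bigg)^{\frac{d+2}{d}} + C_\gamma \fint_{2B'} |F|^2 \, \d x.
\end{align*}
The claim follows from Gehring's lemma in the form of~\cite[Prop.~V.1.1]{Giaquinta}.
\end{proof}

From now on, let $\eps > 0$ be small with $\|u_0\|_{\BMO^{-1}} \leq \eps$. Implicit constants do not depend on $\eps$. For $0 < a \leq 1$ we define
\begin{align*}
 \langle H \rangle_a \coloneqq \sup_{x,\tau} \Big( \frac{\tau}{\eps} \Big)^a \bigg( \fint_{\tau/2}^\tau \|H(t)\|_{x,\sqrt{\tau}}^2 \, \d t \bigg)^{\frac12}, \qquad |z|_a \coloneqq \langle t^{-\frac12} z \rangle_a + \langle \nabla z \rangle_a.
\end{align*}
The definitions, Jensen's inequality and~\eqref{Eq: Product} yield
\begin{align}
\label{Eq: Rules}
 |z|_a \lesssim \sup_{\tau > 0} \frac{\|\ind_\tau z\|_{X_0}}{\eps^a \tau^{1-a}}, \qquad \langle |H|^\theta \rangle_{a\theta} \leq \langle H \rangle_a^\theta, \qquad \langle u \otimes z \rangle_a + \langle z \otimes u \rangle_a \lesssim \|u\|_X |z|_a.
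\end{align}
If a function is supported in $\tau/2 < t < \tau$, only radii with $r^2 > \tau/2$ contribute to its norms in $T$ and $\mathcal{C}$. By~\eqref{Eq: Averages} and the Cauchy--Schwarz inequality,
\begin{align}
\label{Eq: Dyadic piece}
 \|\ind_{(\tau/2,\tau)} H\|_{Y_0} \lesssim \tau \sup_x \bigg( \fint_{\tau/2}^\tau \|H(t)\|_{x,\sqrt{\tau}}^2 \, \d t \bigg)^{\frac12}.
\end{align}
For $a < 1$, a summation over dyadic intervals thus gives, with constants depending on $a$,
\begin{align}
\label{Eq: Dyadic sum}
 \|\ind_\tau H\|_{Y_0} \lesssim \eps^a \tau^{1-a} \langle H \rangle_a \quad \text{and} \quad \|\ind_\tau z\|_{X_0} \lesssim \eps^a \tau^{1-a} |z|_a.
\end{align}
For $a < 1/2$ we even have $\int_0^\tau \|H\|_{x,\sqrt{\tau}}^2 \, \d t \lesssim \eps^{2a} \tau^{1-2a} \langle H \rangle_a^2$, so that Proposition~\ref{Prop: Energy} can be used down to $t = 0$. That is, if $z \in \L^2_\loc([0,\infty);\H^1_w)$ is divergence-free with dissipative flux $\Sigma$, then
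\begin{align}
\label{Eq: Subcritical energy}
 \partial_t z = \IP \dv(\Sigma + H), \quad z(0) = 0 \qquad \Longrightarrow \qquad |z|_a \lesssim \langle H \rangle_a.
\end{align}
Elements of $X$ only correspond to $a = 1$. We close this gap by subtracting an approximate solution. Fix $k \geq 1$ such that $a \coloneqq \theta^k < 1/2$, and a smooth function $0 \leq \zeta \leq 1$ of time with $\zeta = 1$ on $(0,\eps)$, $\zeta = 0$ on $(2\eps,\infty)$ and $|\zeta'| \lesssim 1/\eps$.

\begin{lemma}
\label{Lem: Approximate solution}
If $\eps$ is small enough, there are $v$ and $R$ with $\|v\|_X \lesssim \eps$ and $\langle R \rangle_a \lesssim 1$ such that $v$ is a solution to
\begin{align*}
 \partial_t v = \IP \dv(S(\nabla v) - v \otimes v - R)
\end{align*}
with initial value $u_0$. Moreover, there is $\delta_1 > 0$, independent of $\eps$, such that $|u - v|_a < \infty$ for every solution $u$ to~\eqref{Eq: GNS} with $\|u\|_X \leq \delta_1$.
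\end{lemma}

\begin{proof}
Let $v_0 \coloneqq 0$. For $0 \leq j < k$ let $v_{j+1}$ be the solution from Remark~\ref{Rem: Forcing} with coefficients $\mu_\infty$, initial value $u_0$ and additional forcing $F_j \coloneqq \zeta N(\nabla v_j)$. This is legitimate and gives $\|v_{j+1}\|_X \lesssim \eps$. Indeed, if $\|v_j\|_X \lesssim \eps$, then $\langle F_j \rangle_\theta \lesssim 1$ by~\eqref{Eq: Rules}, hence $\|F_j\|_{Y_0} \lesssim \eps$ by~\eqref{Eq: Dyadic sum} with $\tau = 2\eps$. Since $N$ is Lipschitz continuous and $N(0) = 0$, we also have $\|t^{3/2} \partial_t F_j\|_T \lesssim \|v_j\|_X \lesssim \eps$. \par
We claim that $|v_{j+1} - v_j|_{\theta^j} \lesssim 1$. For $j = 0$ this follows from~\eqref{Eq: Rules}. For $j \geq 1$, the function $z \coloneqq v_{j+1} - v_j$ solves the linear problem for $\mu_\infty$ with initial value $0$ and forcing $F_j - F_{j-1} - v_{j+1} \otimes z - z \otimes v_j$. Remark~\ref{Rem: Causality}, Lemma~\ref{Lem: Product}, Assumption~\ref{Ass: S}~(2),~\eqref{Eq: Rules} and~\eqref{Eq: Dyadic sum} imply
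\begin{align}
\label{Eq: Bootstrap}
 \|\ind_\tau z\|_{X_0} \lesssim \eps \|\ind_\tau z\|_{X_0} + \eps^{\theta^j} \tau^{1 - \theta^j} |v_j - v_{j-1}|_{\theta^{j-1}}^\theta.
\end{align}
We absorb the first term and obtain the claim by induction. \par
Now, put $v \coloneqq v_k$ and $R \coloneqq N(\nabla v_k) - \zeta N(\nabla v_{k-1})$. Then $v$ solves the stated equation. To bound $\langle R \rangle_a$, we use $|R| \lesssim |\nabla (v_k - v_{k-1})|^\theta$ for $\tau \leq \eps$. For $\tau > \eps$ we use $|R| \lesssim |\nabla v_k| + |\nabla v_{k-1}|$ and $\eps / \tau \leq (\eps/\tau)^a$. \par
Finally, we show $|u - v_j|_{\theta^j} < \infty$ for $0 \leq j \leq k$, the case $j = 0$ being clear. On $(0,\eps)$, the function $z \coloneqq u - v_j$ solves the linear problem for $\mu_\infty$ with initial value $0$ and forcing $N(\nabla u) - N(\nabla v_{j-1}) - u \otimes z - z \otimes v_j$. For $\tau \leq \eps$ we thus obtain~\eqref{Eq: Bootstrap} with $\eps + \delta_1$ as the factor in the first term and with $u - v_{j-1}$ in the second. For $\tau > \eps$ it suffices to note that $z \in X_0$.
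\end{proof}

The next lemma provides the map to which we will apply the contraction principle. For $M \geq 1$ let
\begin{align*}
 \cM \coloneqq \{ \tilde u \in X : \|\tilde u\|_X \leq M \eps, \ |\tilde u - v|_a \leq M \}.
\end{align*}

\begin{lemma}
\label{Lem: Self-map}
Let $M^2 \eps \leq 1$ and $\tilde u \in \cM$. There is a solution $u$ to~\eqref{Eq: Stokes} with forcing $F \coloneqq - \tilde u \otimes \tilde u$ and initial value $u_0$ such that $|u - v|_a \lesssim 1$ and $\|u\|_X \lesssim \eps$, with constants independent of $M$.
\end{lemma}

\begin{proof}
We have $\|F\|_Y \lesssim \eps$ by Lemma~\ref{Lem: Product}, and $H \coloneqq R + v \otimes v - \tilde u \otimes \tilde u$ satisfies $\langle H \rangle_a \lesssim 1$ by~\eqref{Eq: Rules}. We set $u \coloneqq v + z$, where
\begin{align*}
 \partial_t z = \IP \dv \big( S(\nabla v + \nabla z) - S(\nabla v) + H \big), \qquad z(0) = 0.
\end{align*}
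If $H$ is replaced by $\ind_{B(0,n)} H$, this problem has a solution in $\L^2_\loc([0,\infty);\H^1_\sigma)$ by the theory of monotone operators~\cite[Sec.~III.4]{Showalter}. Proposition~\ref{Prop: Energy}, applied to differences, shows that these solutions converge to a solution $z$ as $n \to \infty$. By~\eqref{Eq: Subcritical energy} we have $|z|_a \lesssim 1$. In view of~\eqref{Eq: Dyadic sum}, this gives the preliminary bound
\begin{align}
\label{Eq: Preliminary}
 m(\tau) \coloneqq \eps + \|\ind_\tau u\|_{X_0} \lesssim \eps^a \tau^{1-a} \qquad (\tau \geq \eps).
\end{align}
By~\eqref{Eq: X by T} it remains to improve this to $m(\tau) \lesssim \eps$. \par
Let $\ell$ solve the linear problem for $\mu_0$ with forcing $0$ and initial value $u_0$. The function $u$ solves the linear problem for $\mu_\infty$ with forcing $N(\nabla u) + F$, and $\|\ind_{2\eps} N(\nabla u)\|_{Y_0} \lesssim \eps$ by~\eqref{Eq: Rules},~\eqref{Eq: Dyadic sum} and $m(2\eps) \lesssim \eps$. Thus, Proposition~\ref{Prop: Linear} and Remark~\ref{Rem: Causality} show that $u - \ell = \IP \dv \Theta$ on $(0,2\eps)$ with $\|\Theta(t)\|_{x,\sqrt{t}} \lesssim \eps$. The function $y \coloneqq u - \zeta (u - \ell)$ has the initial value $u_0$ and satisfies
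\begin{align*}
 \partial_t y = \IP \dv \big( \mu_0 \nabla y + (1 - \zeta)(N_0(\nabla u) + F) - \zeta' \Theta \big).
\end{align*}
We have $\|\zeta' \Theta\|_{Y_0} \lesssim \eps$ by~\eqref{Eq: Dyadic piece} and $\|\zeta (u - \ell)\|_{X_0} \lesssim \eps$. Therefore, Remark~\ref{Rem: Causality} for $\mu_0$ gives
\begin{align}
\label{Eq: Large times}
 m(\tau) \lesssim \eps + \|\ind_{(\eps,\tau)} N_0(\nabla u)\|_{Y_0}.
\end{align}
Next, apply Lemma~\ref{Lem: Meyers} at time $t$ on $B = B(x,\sqrt{t})$ with $f = \partial_t u(t)$. By~\eqref{Eq: Time derivative}, and by~\eqref{Eq: Lp bound} for $\tilde u$ with $p = 6$, we obtain
\begin{align*}
 \bigg( \fint_{B(x,\sqrt{t})} |\nabla u(t)|^q \, \d x' \bigg)^{\frac1q} \lesssim \frac{m(t)}{t}.
\end{align*}
Let $\beta \coloneqq \min\{\theta, q/2 - 1\}$. Then $|N_0(G)| \lesssim \min\{|G|, |G|^{1+\theta}\} \leq |G|^{1+\beta}$, so that~\eqref{Eq: Preliminary} yields
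\begin{align*}
 \|N_0(\nabla u(t))\|_{x,\sqrt{t}} \lesssim \Big( \frac{m(t)}{t} \Big)^{1+\beta} \lesssim \Big( \frac{\eps}{t} \Big)^{a\beta} \frac{m(t)}{t} \qquad (t \geq \eps).
\end{align*}
With $m_j \coloneqq m(2^j \eps)$, estimates~\eqref{Eq: Large times} and~\eqref{Eq: Dyadic piece} now lead to
\begin{align*}
 m_j \leq C \eps + C \sum_{i=1}^j 2^{-ia\beta} m_i.
\end{align*}
Choose $j_0$ such that $C \sum_{i > j_0} 2^{-ia\beta} \leq 1/2$. The terms with $i \leq j_0$ are $\lesssim \eps$ by~\eqref{Eq: Preliminary}. The others can be absorbed, since $(m_j)$ is finite and nondecreasing. Hence, $\sup_j m_j \lesssim \eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Non-Newtonian}]
Choose $M$ larger than the implicit constants in Lemmas~\ref{Lem: Approximate solution} and~\ref{Lem: Self-map}. Then $v \in \cM$, and the assignment $\tilde u \mapsto u$ maps $\cM$ into itself for small $\eps$. By weak lower semicontinuity of the norm of $X$, the set $\cM$ is complete for the metric $|\tilde u - \tilde u'|_a$. The difference of two images satisfies
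\begin{align}
\label{Eq: Contraction}
 |u - u'|_a \lesssim \langle \tilde u \otimes \tilde u - \tilde u' \otimes \tilde u' \rangle_a \lesssim M \eps |\tilde u - \tilde u'|_a
\end{align}
by~\eqref{Eq: Subcritical energy} and~\eqref{Eq: Rules}. So, there is $\eps_0 > 0$ with $M \eps_0 \leq \delta_1$ such that the map is a contraction whenever $\|u_0\|_{\BMO^{-1}} \leq \eps \leq \eps_0$. For $\eps = \|u_0\|_{\BMO^{-1}}$, the fixed point solves~\eqref{Eq: GNS} and satisfies $\|u\|_X \leq M \|u_0\|_{\BMO^{-1}}$. If $u_0 = 0$, we take $u = 0$. \par
For uniqueness, let $\eps = \eps_0$ and $\delta \coloneqq M \eps_0$. If $u$ and $u'$ are solutions of norm at most $\delta$, then $|u - u'|_a < \infty$ by Lemma~\ref{Lem: Approximate solution}. In particular, $u - u' \in \L^2_\loc([0,\infty);\H^1_w)$. Thus,~\eqref{Eq: Contraction} holds with $\tilde u = u$ and $\tilde u' = u'$, which forces $u = u'$.
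\end{proof}

\section{Counterexamples}
\label{Sec: Counterexamples}

\noindent The first example adapts De Giorgi's unbounded solution of an elliptic system~\cite{DG}. We use rotational vector fields, which are automatically divergence-free.

\begin{proof}[Proof of Theorem~\ref{Thm: Sharpness}~(1)]
Write $\rho = |x|$ and $\omega = x / \rho$, and let $\kappa \coloneqq 1 - d/2$. Define $b(x) \colon \IC^{d \times d} \to \IC^d$ by $b G \coloneqq G^\top \omega + \kappa G \omega$, so that $b^* v = \omega \otimes v + \kappa \, v \otimes \omega$. Let $\gamma \coloneqq 9/4 < d/2$ and
\begin{align*}
 \mu \coloneqq (1 - \vartheta) \Id + \vartheta \, b^* b, \qquad \vartheta \coloneqq \frac{4 \gamma (d - \gamma)}{d^2} \in (0,1).
\end{align*}
These coefficients are real, symmetric, bounded and uniformly positive definite. \par
Let $J \neq 0$ be a real antisymmetric matrix and consider the divergence-free field $u = f(\rho) J x$. Then $\nabla u = \rho f' \, \omega \otimes J\omega + f J^\top$, and hence $b \nabla u = g J \omega$ with $g \coloneqq \rho f' + \frac{d}{2} f$. Moreover,
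\begin{align*}
 \dv(\omega \otimes g J \omega) = \Big( g' + \frac{d-1}{\rho} g \Big) J \omega, \qquad \dv(g J \omega \otimes \omega) = \frac{g}{\rho} J \omega.
\end{align*}
Together with $\Delta u = (f'' + (d+1) f' / \rho) J x$, this gives for $x \neq 0$
\begin{align*}
 \dv(\mu \nabla u) = \Big( f'' + \frac{d+1}{\rho} f' + \frac{\gamma(d - \gamma)}{\rho^2} f \Big) J x = \rho^{-\gamma} \Big( h'' + \frac{n-1}{\rho} h' \Big) J x,
\end{align*}
where $f = \rho^{-\gamma} h$ and $n \coloneqq d + 2 - 2\gamma$. The functions
\begin{align*}
 h_c(t,\rho) \coloneqq \Big( 1 + \frac{t}{c} \Big)^{-\frac n2} \exp \Big( - \frac{\rho^2}{4(c+t)} \Big) \qquad (c > 0)
\end{align*}
satisfy $\partial_t h = h'' + (n-1) h' / \rho$. Put $h \coloneqq h_2 - h_1$ and $u(t,x) \coloneqq \rho^{-\gamma} h(t,\rho) J x$. As $2\gamma < d$, we have $u \in \Cont([0,\infty);\H^1_\sigma)$. As $\gamma < d - 1$, the equation $\partial_t u = \dv(\mu \nabla u)$ holds across the origin. Since $h(0,\rho) = O(\rho^2)$, the initial value $u_0$ is continuous and rapidly decaying, so that $u_0 \in \L^d \subseteq \BMO^{-1}$ and $u = u_\lin$. \par
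Every $g_0 \in \BMO^{-1}$ satisfies
\begin{align}
\label{Eq: Test}
 |\langle g_0, \varphi(\cdot / \lambda) \rangle| \leq C_\varphi \lambda^{d-1} \|g_0\|_{\BMO^{-1}} \qquad (\varphi \in \Cont_c^\infty, \ \lambda > 0).
\end{align}
Let $\varphi(x) = \eta(x) J x$ with a nonnegative bump function $\eta$. For $t > 0$ we have $h(t,0) > 0$, so that $\langle u(t), \varphi(\cdot / \lambda) \rangle$ is of exact order $\lambda^{d - 5/4}$ as $\lambda \to 0$. Hence, $u(t) \notin \BMO^{-1}$. If there were solutions $u^\eps$ with initial values $\eps u_0$ subject to~\eqref{Eq: Main estimates}, then $\eps^{-1} u^\eps(t)$ would be bounded in $\BMO^{-1}$ and would converge to $u(t)$ in $\L^2_w$ by~\eqref{Eq: Sobolev in time}. This again contradicts~\eqref{Eq: Test}. \par
If $d$ is even, choose $J$ with $J^2 = - \Id$. Then $d \geq 6$, so that $u \otimes u \in \Cont([0,\infty);\L^2)$. The field $\dv(u \otimes u) = - f^2 x$ is a gradient and is annihilated by $\IP$.
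\end{proof}

In the second example many lacunary high frequencies feed a single low frequency, as in the work of Bourgain and Pavlovi\'c~\cite{BP}. Here, the transfer is caused by the viscosity and the convective term vanishes.

\begin{proof}[Proof of Theorem~\ref{Thm: Sharpness}~(2)]
Write $y = x_1$ and denote derivatives in $y$ by primes. If $\partial_t \psi = \nu \psi''$ for smooth functions $\psi$ and $\nu$ of $(t,y)$, then the shear flow $u = \psi' e_2$ solves~\eqref{Eq: NS} with $\mu = \nu \Id$ and $\phi = 0$. \par
Fix $0 \leq \zeta \in \Cont_c^\infty((1,2))$ with integral $1$, and a smooth $2\pi$-periodic function $g \geq 0$ with mean $1$ that is supported in $\{\cos y \geq 1/2\}$. For $\alpha > 0$, $0 < \eta < 1$ and integers $n \geq 1$ and $L \geq 3$ let $N_k \coloneqq L^k$ and
\begin{align*}
 f_k(t,y) &\coloneqq N_k^2 \zeta(N_k^2 t) g(N_k y) \cos y, \qquad \varphi_k(t) \coloneqq \int_0^t \e^{(t-s) \partial_y^2} f_k(s) \, \d s, \\
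 \psi &\coloneqq \alpha \sum_{k=1}^n \big( \e^{-N_k^2 t} \cos(N_k y) + \eta \varphi_k \big).
\end{align*}
Then $\partial_t \psi = \psi'' + f$ with $f \coloneqq \alpha \eta \sum_k f_k$, and the supports of the $f_k$ are disjoint. The frequencies of $f_k$ are $j N_k \pm 1$, $j \in \mathbb{Z}$. Expanding $g$ into its Fourier series, we see that $\varphi_k = 0$ for $t \leq N_k^{-2}$, that $|\varphi_k''| \leq C N_k^2$ for all $t$, and that
\begin{align*}
 |\varphi_k''| \leq 1 + C N_k^2 \e^{-N_k^2 t / 8} \qquad (t \geq 4 N_k^{-2}),
\end{align*}
where $C$ depends only on $g$. On the support of $f_k$ we therefore have
\begin{align*}
 - \frac{\psi''}{\alpha N_k^2} \geq \frac{1}{2\e^2} - C \eta - \sum_{i \geq 1} L^{-2i} - \frac{n}{L^2} - C \sum_{i \geq 1} L^{2i} \e^{-L^{2i}/8} \geq \frac{1}{20},
\end{align*}
provided that $\eta$ is small, independently of $n$, and $L$ is large in terms of $n$. Hence, the function $\nu$ that equals $1 + f / \psi''$ on the support of $f$ and $1$ elsewhere is smooth, and it satisfies $|\nu - 1| \leq C \eta$ and $\partial_t \psi = \nu \psi''$. Fix $\eta$ so that also $C \eta \leq \eps$. \par
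The $\BMO$-norm of a lacunary Fourier series is controlled by the $\ell^2$-norm of its coefficients. Thus, $\|u(0)\|_{\BMO^{-1}} \leq C \alpha \sqrt{n}$, and we choose $\alpha \coloneqq \eps / (C \sqrt{n})$. On the other hand, the coefficient of $\cos y$ in each $\varphi_k(1)$ is at least $\e^{-1}$. Convolution with a Schwartz function that isolates the frequencies $\pm e_1$ is bounded from $\BMO^{-1}$ to $\L^\infty$. Consequently,
\begin{align*}
 \|u(1)\|_{\BMO^{-1}} \gtrsim \alpha \eta n \gtrsim \eps \eta \sqrt{n},
\end{align*}
which exceeds $\eps^{-1}$ for large $n$.
\end{proof}

\end{document}
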